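# Stable looptrees and universality of the $O(n)$ model on random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $O(n)$ loop model, $0<n<2$, on random planar maps with arbitrary weights on faces of bounded degree. We prove that its perimeter exponent takes only the four predicted values, and that in the dense phase cluster boundaries converge to the stable looptree of index $(1-\frac1\pi\arccos\frac n2)^{-1}$. For a large class of weights we also show that the dense and dilute phases exist, and we obtain the predicted string susceptibility exponent. Such results were known for exactly solvable weights only. In particular, the looptree conjecture of Curien and Kortchemski holds on triangulations for every $n\in(0,2)$.

## 1 Introduction

Stable looptrees $(\mathscr L_\alpha)_{1<\alpha<2}$ were introduced by Curien and Kortchemski [13]. In [14] they showed that $\mathscr L_{3/2}$ describes the boundary of critical percolation clusters on random triangulations, and conjectured that the whole family arises in the same way from the $O(n)$ model.

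Behind this conjecture lies the prediction that the critical behaviour of the model depends on $n$ and on the phase, and not on the local weights. So far this has been checked only for weights which allow an explicit solution. In this paper we treat all finitely supported face weights, apart from one parity exception.

$$\text{Throughout, } n\in(0,2)\ \text{ and }\ b=\tfrac1\pi\arccos\tfrac n2\in(0,\tfrac12).$$

**The model.** The *perimeter* of a rooted planar map is the degree of its root face, whose boundary need not be simple. The map of perimeter $0$ is a single vertex. A *loop configuration* is a family of disjoint simple cycles of the dual graph which avoid the root face. A face crossed by a loop has *type* $(i,j)$ if, besides its two crossed edges, it has $i$ edges on one side of the loop and $j$ on the other.

Fix finitely supported non-negative weights $g=(g_k)_{k\ge3}$ and $h=(h_{i,j})_{i+j\ge1}$, with $h_{i,j}=h_{j,i}$ and $h\neq0$. A map with a loop configuration receives a factor $n$ per loop, $g_k$ per uncrossed inner face of degree $k$, and $h_{i,j}$ per face of type $(i,j)$. Let $F_\ell$ be the total weight of configurations of perimeter $\ell$. The weights are *admissible* if every $F_\ell$ is finite. We then write $\mathfrak m_\ell$ for a configuration of perimeter $\ell$ sampled proportionally to its weight, and $V_\ell$ for its number of vertices. Set
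$$H(x,y)=\sum_{i,j}h_{i,j}x^iy^j,\qquad D=\deg_xH .$$
Triangulations correspond to $H=h_0(x+y)$, and quadrangulations to $H=h_1xy+h_2(x^2+y^2)$. The *rigid* model is the case $h_2=0$.

The model is *bipartite* if all faces of positive weight have even degree. In this case perimeters are always understood to be even. We exclude the bipartite models for which $H$ is even in each variable, since a parity effect then doubles $n$.

**Universal exponents.** Our first result classifies the possible behaviours of the partition function.

**Theorem 1.1 (Perimeter exponent).** *For all admissible weights there are $C,\gamma>0$ such that $H(\gamma,\gamma)\le1$ and $F_\ell\sim C\gamma^\ell\ell^{-a}$ as $\ell\to\infty$, where*
$$a\in\{\tfrac32,\tfrac52\}\ \text{ if }H(\gamma,\gamma)<1,\qquad a\in\{2-b,\,2+b\}\ \text{ if }H(\gamma,\gamma)=1.$$

The weights are called *subcritical*, *generic*, *dense* or *dilute* when $a$ equals $\frac32$, $\frac52$, $2-b$ or $2+b$ respectively.

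**Stable looptrees as limits of cluster boundaries.** The *clusters* are the connected components left after deleting the edges crossed by loops. Let $\partial\mathfrak m_\ell$ be the graph formed by the boundary of $\mathfrak m_\ell$, with its own graph distance. Given the exterior of a loop whose inner contour has length $\ell$, its interior is distributed as $\mathfrak m_\ell$. Thus $\partial\mathfrak m_\ell$ is the outer boundary of a cluster conditioned to have perimeter $\ell$.

**Theorem 1.2 (Looptrees).** *For all dense weights there is $C>0$ such that, with $\alpha=1/(1-b)$,*
$$\ell^{-1/\alpha}\cdot\partial\mathfrak m_\ell\ \xrightarrow[\ell\to\infty]{(d)}\ C\cdot\mathscr L_\alpha$$
*for the Gromov–Hausdorff topology.*

The cluster containing the boundary is the *gasket*. Combining Theorem 1.1 with the theorem of Curien, Miermont and Riera [15] gives its scaling limit.

**Corollary 1.3.** *For all bipartite dense (resp. dilute) weights, the gasket of $\mathfrak m_2$ conditioned to have $N$ vertices, with distances multiplied by $N^{-1/(2a-1)}$, converges in distribution to a multiple of the stable gasket (resp. carpet) of index $a-\frac12$.*

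**Phase diagram and volume.** Fix $g\ne0$ and $h$, and consider the weights $(sg,th)$ for $s,t>0$. We assume one of the following.

- **(A)** $n<1$, and $h$ is arbitrary.
- **(B)** $n\in(0,2)$ is arbitrary and $H=H_0+\eta H_1$. Here $H_0=h_0(x+y)+h_1xy\neq0$, the polynomial $H_1$ comes from arbitrary weights, and $0\le\eta\le\eta_0$ for some $\eta_0>0$ depending on $n,g,H_0,H_1$.

**Theorem 1.4 (Phase diagram).** *Assume (A) or (B). For $\vartheta>0$, the ray $\{s=\vartheta t\}$ has a last admissible point $p(\vartheta)$. This point depends continuously on $\vartheta$, is never subcritical, and is generic for large $\vartheta$.*

*If (B) holds or if $n<1/(2D^2)$, then $p(\vartheta)$ is dense for small $\vartheta$, and dilute for at least one $\vartheta$.*

Triangulations satisfy (B) with $\eta=0$, so Theorems 1.2 and 1.4 prove the conjecture of [14] on triangulations for every $n$. Taking $\eta>0$ gives, for every $n$, dense and dilute models with faces of any prescribed types.

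**Theorem 1.5 (Volume).** *Assume (A) or (B), and let $(sg,th)$ be dense or dilute. Then $\mathbb E[V_\ell]\sim C\ell^{\,a-b}$ as $\ell\to\infty$. For fixed $\ell\geq1$,*
$$\mathbb P(V_\ell>N)\asymp N^{-1-\tau},\qquad \tau=\frac{2b}{a-b}=\begin{cases}b/(1-b)&\text{(dense)},\\ b&\text{(dilute)}.\end{cases}$$

The number $-\tau$ is the string susceptibility exponent predicted in [19].

**Earlier work.** The exponents were found in the physics literature by solving the model on triangulations [17, 19]. Borot, Bouttier and Guitter [6] introduced the gasket decomposition and the functional equation used below. They derived the values $2\pm b$ for general weights from a power-law ansatz. The local solutions $w^{1\pm b}$ of Lemma 3.1 also come from these works.

The rigorous results that we know of concern solvable weights:

- Budd and Chen [11] established the phase diagram of the rigid model, and [11] also contains its mean volume.
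- Richier [20] deduced the looptree limit for the rigid model. Section 4.1 follows his method.
- Triangulations with bending energy are studied in [5], fully packed triangulations in [2], and Ising clusters on triangulations in [1].

When $D\ge2$, the equation $H(x,y)=1$ has several branches and no explicit solution is known. We solve the functional equation only near the endpoint of its cut, and use positivity to decide which local solution occurs. A contraction estimate for the nesting of loops (Lemma 2.3) then replaces the explicit solution in Theorems 1.4 and 1.5.

Our results have limits. Each face is crossed at most once. Theorems 1.4 and 1.5 require (A) or (B). We prove neither uniqueness of the dilute point nor a metric scaling limit for the whole map.

**Outline.** Section 2 describes the gasket and proves the a priori estimates. Section 3 establishes Theorems 1.1, 1.4 and 1.5. Section 4 deals with scaling limits. The letters $c,C$ denote positive constants which may change from line to line.

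## 2 Defining the gasket

### 2.1 Boltzmann maps

Let $q=(q_k)_{k\ge1}$ be non-negative. Let $W_\ell(q,u)$ be the total weight of maps of perimeter $\ell$, with a factor $q_k$ per inner face of degree $k$ and $u$ per vertex. For $R,S\ge0$ set
$$\xi(z)=S+\sqrt R\,(z+z^{-1}),\qquad m_{k,L}=[z^L]\,\xi(z)^k,\qquad K_{\ell,k}=\sum_{L\ge1}L\,m_{\ell,L}\,m_{k,L}.$$
Let $X_u=(R_u,S_u)$ be the smallest non-negative solution of
$$(R,S)=(u,0)+\Phi(R,S),\qquad \Phi(R,S)=\sum_{k\geq1}q_k\big(\sqrt R\,m_{k-1,1},\ m_{k-1,0}\big).\tag{2.1}$$
The coordinates of $\Phi$ are power series in $R,S$ with non-negative coefficients. The formulas for pointed and annular maps [9, 16] state that, with $m$ and $K$ evaluated at $X_u$,
$$\partial_uW_\ell=m_{\ell,0},\qquad \partial_{q_k}W_\ell=\tfrac1kK_{\ell,k}.\tag{2.2}$$

Assume that $W_\ell=W_\ell(q,1)$ is finite for all $\ell$. Then $(R,S)=X_1$ is finite [3], and we put
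$$\gamma=S+2\sqrt R\ge2,\qquad\gamma_-=S-2\sqrt R.$$
If $q_k>0$ for some odd $k$, then $S>0$, so $\gamma_->-\gamma$. Otherwise $S=0$ and we discard the second equation in (2.1).

The *one-cut lemma* [7] states that $W_\ell=\int y^\ell\rho(dy)$ for a probability measure $\rho$ on $[\gamma_-,\gamma]$. Moreover, $\mathcal W(x)=\int\rho(dy)/(x-y)$ has continuous boundary values on each side of $(\gamma_-,\gamma)$, and there
$$\mathcal W(x+i0)+\mathcal W(x-i0)=x-\sum_kq_kx^{k-1}.\tag{2.3}$$

**Lemma 2.1.** *Suppose that $q_k>0$ for some $k\ge4$, and let $J$ be the Jacobian matrix of $\Phi$ at $X_1$. Then*
$$c\,\gamma^\ell\ell^{-5/2}\le W_\ell\le C\gamma^\ell\ell^{-3/2}.$$
*The spectral radius of $J$ is at most $1$. If it equals $1$, then $W_\ell=o(\gamma^\ell\ell^{-3/2})$.*

*Proof.* Write $\gamma_u=S_u+2\sqrt{R_u}$. By (2.2), $W_\ell=\int_0^1m_{\ell,0}\,du$. By the local limit theorem, $m_{\ell,0}\asymp\gamma_u^\ell\ell^{-1/2}$ uniformly in $u\in[\frac12,1]$. Smaller values of $u$ give an exponentially smaller contribution.

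Since $X_u$ is a power series in $u$ with non-negative coefficients, its derivative is finite for $u<1$. It satisfies $X_u'=(1,0)+J_uX_u'$, where the Jacobian $J_u$ is irreducible. Hence $J_u$ has spectral radius less than $1$, and $J$ is finite with spectral radius at most $1$.

We have $R_u'\ge1$, so $\gamma-\gamma_u\ge c(1-u)$. This gives the upper bound. If $J$ has spectral radius $1$, then $R_u'\to\infty$ as $u\uparrow1$, which gives the last assertion.

For the lower bound, let $\pi$ be a positive row vector with $\pi J\le\pi$, and let $\delta=X_1-X_u\ge0$. The term of index $k\geq4$ in $\Phi$ contains monomials of degree at least two in $R$ and, if $S>0$, in $S$. For $u\ge\frac12$, Taylor's formula therefore gives
$$c|\delta|^2\le\pi\big(\Phi(X_u)-\Phi(X_1)+J\delta\big)=\pi\big((1-u,0)-\delta+J\delta\big)\le C(1-u).$$
Thus $\gamma-\gamma_u\le C\sqrt{1-u}$, and it remains to integrate over $u\geq1-\ell^{-2}$. ∎

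The constant $c$ in the lemma is uniform as long as $\gamma$ is bounded above and one fixed $q_k$ with $k\ge4$ is bounded below. In the non-bipartite case we also need one fixed weight of odd index to be bounded below.

### 2.2 The gasket decomposition

An inner face of the gasket is either an uncrossed face, or contains the ring of faces crossed by a loop, with an arbitrary configuration inside the ring. Set
$$B_{k,k'}=n\,[x^ky^{k'}]\big(-\log(1-H(x,y))\big).$$
This matrix is symmetric and non-negative. The number $kB_{k,k'}$ is $n$ times the weight of rings with outer length $k$, inner length $k'$ and a marked outer edge. Hence [6]
$$F_\ell=W_\ell(q,1),\qquad q_k=g_k+k\,(BF)_k .\tag{2.4}$$
Iterating (2.4) from $(1,0,0,\dots)$ counts configurations of increasing nesting depth. Consequently $F$ is bounded by any supersolution of (2.4).

From now on, $R,S,\gamma,\rho,m,K$ refer to the sequence $q$ in (2.4). Long rings show that Lemma 2.1 applies. A ring made of one face shows that $S>0$ whenever a crossed face of odd degree is allowed. Thus $S=0$ exactly when the model is bipartite.

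**Lemma 2.2.** *For admissible weights, $H(\gamma,\gamma)\le1$.*

*Proof.* By (2.1), $\sum q_kx^k<\infty$ for $0<x<\gamma$. Moreover
$$\sum_k\frac{q_k-g_k}{k}x^k=n\sum_{r\ge1}\frac{I_r}{r},\qquad I_r=\int\big(H(x,y)^r-H(0,y)^r\big)\rho(dy),$$
and $I_r\ge0$ because the moments of $\rho$ are non-negative.

If $H(\gamma,\gamma)>1$, choose $x,y_1<\gamma$ with $H(x,y_1)>\max(1,H(0,\gamma))$. Lemma 2.1 implies $\rho([y_1,\gamma])>0$. For even $r$,
$$I_r\ge\rho([y_1,\gamma])H(x,y_1)^r-H(0,\gamma)^r,$$
so the series diverges. This is a contradiction. ∎

Consider now the family $(sg,th)$. Some point $(s_0,s_0)$ is admissible, because the number of configurations grows at most exponentially with the number of faces. By Lemma 2.2, $t$ is bounded on the admissible set, and $\gamma$ is bounded where $t\ge s_0$.

Pick $k$ with $g_k>0$. Equation (2.1) gives $S\ge q_k(S^{k-1}+R^{(k-1)/2})$ if $k$ is odd, and $R\ge q_k(RS^{k-2}+R^{k/2})$ if $k$ is even. Hence $s$ is bounded, and $\gamma$ is bounded where $s\ge s_0$. By monotonicity in the weights,
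$$s,\ t\ \text{ and }\ \gamma\ \text{ are bounded on the admissible set.}\tag{2.5}$$
Under (B) these bounds are uniform in $\eta\le1$. Let $\gamma_{\max}$ denote the bound on $\gamma$. When we work at a point of the family, the factors $s$ and $t$ are absorbed in $g$, $H$ and $B$.

### 2.3 The nesting operator

The operator $T=KB$ describes the passage from one cluster to a cluster nested directly inside it.

**Lemma 2.3 (Contraction).** *Assume (A) or (B). There is $\theta<1$ with the following property. Let $K$ be formed from any $R\ge1$ and $S\ge0$, and set $\gamma_0=S+2\sqrt R$. If $\gamma_0\le y\le\gamma_{\max}+1$ and $H(y,y)\le1$, then*
$$\sum_{k,k'}K_{\ell,k}B_{k,k'}\,y^{k'}\le\theta\,\gamma_0^\ell\qquad(\ell\ge0).$$

*Proof.* The left-hand side is $n\sum_{L\ge1}m_{\ell,L}\lambda_L$, where
$$\lambda_L=L\,[z^L]\big(-\log(1-H(\xi(z),y))\big)\ge0.$$
By symmetry of $\xi$, we have $\sum_{L\ge1}m_{\ell,L}\le\gamma_0^\ell/2$.

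Let $x_i$ be the roots of $H(\cdot,y)=1$, which have modulus at least $\gamma_0$. Write $x_i=\xi(z_i)$ with $|z_i|\ge1$. Since $1-\xi(z)/x_i$ is a multiple of $(1-z/z_i)(1-1/(zz_i))$,
$$\lambda_L=\sum_iz_i^{-L}\le D.\tag{2.6}$$
When some $|z_i|$ equals $1$, this follows by monotone approximation.

*Case (B).* Fix a large $M$. The affine function $x\mapsto1-tH_0(x,y)$ is at least $\frac12$ at $x=0$. Its modulus is therefore at least $\frac14$ on one of the circles $|x|=M$ and $|x|=3M$. For small $\eta$, Rouché's theorem shows that at most one $x_i$ has modulus less than $M$. The other roots satisfy $|z_i|\ge M/\gamma_0$. Thus $\lambda_L\le1+D\gamma_0/M$, and we can take $\theta$ arbitrarily close to $n/2$.

*Case (A).* The Laurent polynomial $H(\xi(z),y)$ is the step generating function of a possibly killed random walk. Let $\psi(z)=\sum\psi_jz^j$ be the generating function of its first strict ascending ladder height. Let $(u_j)$ be the associated renewal sequence, and put $U_j=u_0+\dots+u_j$.

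The Spitzer–Baxter identity [18] gives $\sum\lambda_Lz^L=z\psi'(z)/(1-\psi(z))$. Therefore, with $\bar\psi_i=\sum_{j\ge i}\psi_j$,
$$\sum_{L\le N}\lambda_L=\sum_jj\psi_jU_{N-j}\le\sum_{i\geq 1}\bar\psi_iU_{N-i}=\sum_{r=1}^N\sum_{i\geq 1}\bar\psi_iu_{r-i}\le N.$$
Indeed, the last inner sum is the probability that the renewal process has a point in $[r,\infty)$.

Expanding $\xi^\ell$ by the binomial formula shows that $m_{\ell,L+2}\le m_{\ell,L}$ for $L\geq0$. Thus $\tilde m_L=\max(m_{\ell,L},m_{\ell,L+1})$ is non-increasing. Summation by parts yields
$$\sum_{L\geq1} m_{\ell,L}\lambda_L\le\sum_{L\ge1}\tilde m_L\le\gamma_0^\ell,$$
so $\theta=n$ works. ∎

Let $F^\bullet_\ell=F_\ell\,\mathbb E[V_\ell]$ be the weight of configurations with a marked vertex. Sort these by the number $j$ of loops surrounding that vertex. By (2.2) and (2.4),
$$F^\bullet=\sum_{j\ge0}T^jm_{\cdot,0}.\tag{2.7}$$
Under (A) or (B), Lemma 2.3 gives
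$$\sum_{j\geq0}\big(T^j(\gamma^k)_{k\geq0}\big)_\ell\le\frac{\gamma^\ell}{1-\theta},\qquad\text{hence}\qquad c\,\gamma^\ell\ell^{-1/2}\le F^\bullet_\ell\le\frac{\gamma^\ell}{1-\theta}.\tag{2.8}$$

## 3 Properties of the loop model

### 3.1 A local functional equation

**Lemma 3.1.** *Let $\beta\in(0,\frac12]$ and $\nu=2\cos\pi\beta$. Let $\varphi$ be holomorphic in a disc centred at $0$ and slit along $\mathbb R_-$. Assume that $\varphi$ is continuous up to both sides of the open slit, and that $|\varphi(w)|\le C\operatorname{dist}(w,\mathbb R_-)^{-C}$. Suppose that, on the slit,*
$$\varphi(w+i0)+\varphi(w-i0)+\nu\,\varphi(-w)=P(w),$$
*with $P$ holomorphic in the disc. Then*
$$\varphi(w)=\varphi_0(w)+w^{1-\beta}A_1(w^2)+w^{1+\beta}A_2(w^2),$$
*where $\varphi_0$ is holomorphic and $A_1,A_2$ are meromorphic at $0$.*

*Proof.* Subtracting $\varphi_0=P_{\rm even}/(2+\nu)+P_{\rm odd}/(2-\nu)$, we may assume that $P=0$. Put $\phi(\zeta)=\varphi(e^\zeta)$ for $|\operatorname{Im}\zeta|\le\pi$. Let $\omega_1=e^{i\pi(1-\beta)}$ and $\omega_2=e^{i\pi(1+\beta)}$. These are the two distinct roots of $\omega^2+\nu\omega+1$.

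For $-\pi\le\operatorname{Im}\zeta\le0$ define
$$\phi_1(\zeta)=\phi(\zeta+i\pi)-\omega_2\phi(\zeta),\qquad \phi_2(\zeta)=\phi(\zeta+i\pi)-\omega_1\phi(\zeta).$$
The equation says that $\phi_j(\zeta)=\omega_j\phi_j(\zeta-i\pi)$ for real $\zeta$. By Morera's theorem, $e^{-(1-\beta)\zeta}\phi_1$ and $e^{-(1+\beta)\zeta}\phi_2$ are holomorphic functions of $w^2=e^{2\zeta}$ in a punctured disc. Since $\phi=(\phi_1-\phi_2)/(\omega_1-\omega_2)$, we get the stated form.

It remains to exclude essential singularities. We have $|A_j(w^2)|\le C|\operatorname{Im}w|^{-C}$, and $|w^2-r^2|=2r|\operatorname{Im}w|$ on the circle $|w|=r$. For a large integer $N$, apply the maximum principle on $\{r/2\le|w|\le2r\}$ to
$$A_j(w^2)\,(w^2-r^2/4)^N(w^2-4r^2)^N.$$
This bounds $|A_j(w^2)|$ on $|w|=r$ by a power of $1/r$. ∎

Set $\beta=b$ if $H(\gamma,\gamma)=1$, and $\beta=\frac12$ if $H(\gamma,\gamma)<1$.

**Proposition 3.2.** *Let $0\le f_\ell\le C\gamma^\ell$, with $f_\ell=0$ for odd $\ell$ in the bipartite case. Suppose that $\mathcal G(x)=\sum f_\ell x^{-\ell-1}$ extends holomorphically to $\mathbb C\setminus[\gamma_-,\gamma]$, grows at most polynomially near the cut, and has continuous boundary values on $(\gamma_-,\gamma)$. Suppose also that*
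$$\mathcal G(x+i0)+\mathcal G(x-i0)+\sum_kk\,(Bf)_k\,x^{k-1}\tag{3.1}$$
*is a polynomial on $(\gamma_-,\gamma)$. Then either $f_\ell\gamma^{-\ell}$ decays exponentially, or $f_\ell\sim C\gamma^\ell\ell^{-e}$ with $C>0$ and $e\in2\mathbb Z\pm\beta$.*

*Proof.* For $0<x<\gamma$, the last term in (3.1) is
$$\frac{n}{2\pi i}\oint\mathcal G(y)\,\frac{\partial_xH(x,y)}{1-H(x,y)}\,dy,\tag{3.2}$$
where the contour encloses the cut and no zero of $1-H(x,\cdot)$. If $H(\gamma,\gamma)<1$, this is holomorphic near $x=\gamma$. Lemma 3.1 then applies with $\nu=0$ and $w=x-\gamma$.

Suppose that $H(\gamma,\gamma)=1$. The only zero of $1-H(\gamma,\cdot)$ on the cut is $\gamma$. Indeed, $|H(\gamma,y)|<1$ for $|y|<\gamma$. The point $-\gamma$ belongs to the cut only in the bipartite case, and there $H(\gamma,-\gamma)<1$ by our parity assumption.

Near $(\gamma,\gamma)$, the equation $H(x,y)=1$ defines a holomorphic function $y=\sigma(x)$. By symmetry of $H$, this function is an involution with $\sigma'(\gamma)=-1$. The fraction in (3.2) has residue $\sigma'(x)$ at $y=\sigma(x)$. Push the contour across this pole to a contour which does not depend on $x$. We find that
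$$\mathcal G(x+i0)+\mathcal G(x-i0)-n\,\sigma'(x)\,\mathcal G(\sigma(x))$$
extends holomorphically near $\gamma$.

Use the local coordinate $w=(x-\sigma(x))/2$, in which $\sigma$ becomes $w\mapsto-w$, and put $\varphi(w)=\mathcal G(x(w))x'(w)$. Then $\varphi(-w)=-\sigma'(x)\mathcal G(\sigma(x))x'(w)$. So Lemma 3.1 applies with $\nu=n$.

In both cases, $\mathcal G$ is either holomorphic at $\gamma$, or has a convergent expansion there whose first non-holomorphic term is a multiple of $(x-\gamma)^{e-1}$, with $e\in2\mathbb Z\pm\beta$. It has no other singularity on $|x|=\gamma$, except for the symmetric one at $-\gamma$ in the bipartite case. The conclusion follows by singularity analysis [21, Ch. VI]. ∎

*Proof of Theorem 1.1.* By (2.3) and (2.4), Proposition 3.2 applies to $f=F$. Lemma 2.1 excludes exponential decay and forces $e\in[\frac32,\frac52]$. Hence $e=2\pm\beta$. ∎

### 3.2 The phase diagram

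We first show that a subcritical point can be increased.

**Lemma 3.3.** *Assume (A) or (B). If $(g,h)$ is subcritical, then $((1+\delta)g,(1+\delta)h)$ is admissible for some $\delta>0$.*

*Proof.* By Theorem 1.1, $H(\gamma,\gamma)<1$. By Lemma 2.1, $J$ has spectral radius less than $1$. Choose $y\in(\gamma,\gamma+1)$ with $H(y,y)<1$. Let $f_\ell=y^\ell$ for $\ell\geq1$, restricted to even $\ell$ in the bipartite case, and let $f_0=0$.

Let $B'$ correspond to $(1+\delta)h$, and set
$$q'_k=(1+\delta)g_k+k\big(B'(F+\varepsilon f)\big)_k=q_k+\varepsilon k(B'f)_k+r_k .$$
Then $r_k\ge0$ and $\sum r_ky^k\le C\delta$. For small $\varepsilon$ and $\delta$, the implicit function theorem gives a solution of (2.1) for $q'$ close to $(R,S)$. In particular, the parameter $\gamma'$ of $q'$ is at most $y$.

The function $W_\ell$ has non-negative coefficients in $q$, and $K_{\ell,k}/k\le(\gamma')^{\ell+k}$ at $q'$. By convexity, (2.2) and Lemma 2.3,
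$$W_\ell(q',1)-W_\ell(q,1)\le\sum_k(q_k'-q_k)\,\partial_{q_k}W_\ell(q',1)\le(\varepsilon\theta+C\delta)\,y^\ell .$$
Taking $\delta\le(1-\theta)\varepsilon/C$ shows that $F+\varepsilon f$ is a supersolution of (2.4) for the larger weights. ∎

The next estimate separates the dense phase from the other two critical phases. Its starting point, (3.3), expresses the fact that the peeling walk of the gasket is centred, as in [10]. Put
$$M=\int\frac{\rho(dy)}{(\gamma-y)^2}=\sum_{\ell\geq0}(\ell+1)F_\ell\gamma^{-\ell-2},$$
which is finite if and only if $a>2$.

**Lemma 3.4.** *Assume that (B) holds or that $n<1/(2D^2)$. There is $c>0$ such that every point of the family with $a>2$ satisfies*
$$1+cM\le\sum_k(k-1)g_k\gamma^{k-2}.$$

*Proof.* When $a>2$, the local expansion of $\mathcal W$ shows that $\mathcal W'$ is continuous at $\gamma$, with value $-M$. Differentiating (2.3) and letting $x\uparrow\gamma$ gives
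$$1+2M=\sum_k(k-1)g_k\gamma^{k-2}+n\int Q(y)\,\rho(dy),\tag{3.3}$$
where
$$Q(y)=\Big(\frac{\partial_x^2H}{1-H}+\frac{(\partial_xH)^2}{(1-H)^2}\Big)(\gamma,y).$$
The passage to the limit is justified by the following bound, valid for all weights. Let $r=|y|/\gamma$ and $\mu=\gamma\,\partial_xH(\gamma,\gamma)=\gamma\,\partial_yH(\gamma,\gamma)$. Then
$$1-H(\gamma,|y|)\ge(1-r)\mu/D,\qquad \gamma\,\partial_xH(\gamma,|y|)\le\mu,\qquad\gamma^2\partial^2_xH(\gamma,|y|)\le D\mu .$$
Consequently $|Q(y)|\le Q(|y|)\le2D^2(\gamma-|y|)^{-2}$. Since the moments of $\rho$ are non-negative, $\int(\gamma-|y|)^{-2}\rho(dy)\le2M$. The last term in (3.3) is therefore at most $4nD^2M$. This proves the lemma when $n<1/(2D^2)$.

Under (B), let $\kappa=h_0+h_1\gamma$. By (2.5), for $y\in[-\gamma,\gamma)$,
$$1-H(\gamma,y)\ge H(\gamma,\gamma)-H(\gamma,y)\ge t(\kappa-C\eta)(\gamma-y).$$
Also $|\partial_xH(\gamma,y)|\le t(\kappa+C\eta)$ and $|\partial_x^2H(\gamma,y)|\le Ct\eta$. Hence $Q(y)\le(1+C\eta)(\gamma-y)^{-2}$. It suffices to take $\eta_0$ so small that $n(1+C\eta_0)<2$. ∎

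*Proof of Theorem 1.4.* The admissible set is bounded, contains all small $(s,t)$, and is stable under decreasing either coordinate. Its radial function is therefore positive and continuous. Since $F_\ell\le\gamma_{\max}^\ell$, monotone convergence shows that the endpoint $p(\vartheta)$ is admissible. By Lemma 3.3, it is not subcritical.

As $\vartheta\to\infty$ we have $t\to0$. Then $H(\gamma,\gamma)<1$ by (2.5), so $p(\vartheta)$ is generic.

Now assume the hypothesis of Lemma 3.4. As $\vartheta\to0$ we have $s\to0$, and the right-hand side in that lemma tends to $0$. Hence $a<2$, and $p(\vartheta)$ is dense for small $\vartheta$.

To find a dilute point, we show that $F_\ell$ and $\gamma$ are continuous along the curve. By Euler's formula, a configuration has at most twice as many inner faces as vertices. Dividing all face weights by $1+\delta$ thus decreases $F_\ell$ by at most $2\delta F_\ell^\bullet\le C\delta\gamma_{\max}^\ell$, by (2.8). Together with monotonicity, this shows that $F_\ell$ is continuous in $\vartheta$. So is $\gamma$, by the locally uniform bounds $c\gamma^\ell\ell^{-5/2}\le F_\ell\le\gamma^\ell$.

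It follows that the generic parameters, which are those with $H(\gamma,\gamma)<1$, form an open set. On $\{a>2\}$, Lemma 3.4 bounds $M$ uniformly, so this set is closed by Fatou's lemma. The dense parameters therefore form an open set as well. These two disjoint non-empty open sets cannot cover $(0,\infty)$, and any remaining parameter is dilute. ∎

### 3.3 The volume

In this subsection (A) or (B) holds and $H(\gamma,\gamma)=1$. We prove Theorem 1.5 in three steps.

**Step 1: the mean.** Let $U_k=(BF^\bullet)_k$ and $U(x)=\sum_{k\ge1}U_kx^k$. By (2.8), $U$ is dominated coefficientwise by a multiple of $-\log(1-H(x,\gamma))$. Thus $U\circ\xi$ is integrable on the unit circle and analytic away from $\pm1$. By (2.6), its Fourier coefficients satisfy $0\le L\hat U_L\le C$.

Equation (2.7) reads $F^\bullet_\ell=m_{\ell,0}+\sum_{L\geq1}L\,m_{\ell,L}\hat U_L$. We use the elementary identity
$$\sum_\ell m_{\ell,L}\,\xi(z)^{-\ell-1}=\frac{z^{-L}}{\sqrt R\,(z-z^{-1})},$$
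valid for $L\geq 0$ and large $|z|$. It shows that $\mathcal G(x)=\sum F^\bullet_\ell x^{-\ell-1}$ extends to the complement of the cut by
$$\mathcal G(\xi(z))=\frac{1+\sum_{L\ge1}L\hat U_Lz^{-L}}{\sqrt R\,(z-z^{-1})},\qquad|z|>1.$$
This function has polynomial growth near the cut.

The series $\sum_{L\geq1}\hat U_Lz^{-L}$ is a Cauchy transform of $U\circ\xi$, so it extends analytically across the unit circle away from $\pm1$. Adding the values of $\mathcal G\circ\xi$ at $z$ and $1/z$ on the circle gives
$$\mathcal G(x+i0)+\mathcal G(x-i0)=-U'(x).$$
Proposition 3.2 therefore applies, and (2.8) forces $e\in[0,\frac12]$. Hence $e=b$, that is,
$$F_\ell^\bullet\sim C\gamma^\ell\ell^{-b}.\tag{3.4}$$
Dividing by $F_\ell$ proves the first assertion of the theorem.

**Step 2: the loops around a marked vertex.** Let $\mathbb P^\bullet_\ell$ be the law of a configuration of perimeter $\ell$ with a marked vertex. Let $k_i$ and $\ell_i$, for $1\leq i\leq j$, be the outer and inner lengths of the successive rings around this vertex. Set $\ell_0=\ell$ and $\Lambda=\ell_0+\sum_i(k_i+\ell_i)$. The probability of such a sequence is
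$$\frac1{F^\bullet_\ell}\prod_{i=1}^jK_{\ell_{i-1},k_i}B_{k_i,\ell_i}\cdot m_{\ell_j,0}.\tag{3.5}$$
We claim that
$$\mathbb E^\bullet_\ell[\Lambda^b]\le C\ell^b\quad\text{for all }\ell\geq1,\qquad 1-\mathbb E^\bullet_\ell[e^{-\varepsilon\Lambda}]\asymp\varepsilon^{2b}\quad\text{for fixed }\ell,\ \varepsilon\downarrow0.\tag{3.6}$$

The numbers $h_{i,j}\gamma^{i+j}$ form the step distribution of a walk $(Z_r,Z_r')$, and
$$B_{k,k'}\gamma^{k+k'}=n\sum_{r\geq1}\tfrac1r\,\mathbb P(Z_r=k,\,Z'_r=k').$$
The steps are bounded and the two coordinates have the same positive drift. Up to an error exponentially small in $k$, only $k'\asymp k$ and $r\asymp k$ contribute. The expected number of visits of $Z$ to a given point is bounded. Its expected number of visits to the even points of $[N,2N]$ is of order $N$. By (3.4),
$$U_k\gamma^k\le Ck^{-1-b},\qquad\sum_{N\le k\le2N}U_k\gamma^k\ge cN^{-b}\quad\text{for large }N.\tag{3.7}$$

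For the first claim, use $\Lambda^b\le\sum_i\ell_i^b+\sum_ik_i^b$. We have $k^bF_k^\bullet\le C\gamma^k$. Also
$$\sum_kK_{\ell,k}\,k^bU_k\le C\sum_{k\ge1}K_{\ell,k}\frac{\gamma^{-k}}k=C\sum_{L\ge1}m_{\ell,L}\le C\gamma^\ell,$$
where the equality is the computation (2.6) for the single root $\gamma$. By (3.5) and (2.8), both sums have expectation at most $C\gamma^\ell/F_\ell^\bullet\le C\ell^b$.

For the second claim, fix $\ell$ and let $Y=\sum_{j\ge0}T^jK$, which is symmetric. We first check that
$$Y_{\ell,k}\asymp F_k^\bullet\qquad(k\geq1).$$
By the local limit theorem, $K_{k,\ell}\asymp m_{k,0}$. Let $v_k=m_{k,0}\mathbf 1_{k\ge1}+T_{k,0}$. Then $v_k\asymp K_{k,\ell}$, because $B_{k',0}\gamma^{k'}$ decays exponentially and $K_{k,k'}\le Ck'\gamma^{k'}m_{k,0}$. By (2.7), $F^\bullet$ coincides with $\sum_jT^jv$ on the positive integers. Since $Y_{\cdot,\ell}=\sum_jT^jK_{\cdot,\ell}$, the comparison follows.

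The expected numbers of indices $i\ge1$ with $k_i=k$ and with $\ell_i=k$ are respectively
$$\frac{Y_{\ell,k}U_k}{F^\bullet_\ell}\asymp F^\bullet_kU_k,\qquad\frac{(YB)_{\ell,k}F^\bullet_k}{F^\bullet_\ell}\asymp F^\bullet_k\,(U_k-B_{k,0}).$$
By (3.4) and (3.7), both are $O(k^{-1-2b})$. Summing against $\min(1,\varepsilon k)$ gives the upper bound in (3.6), since $2b<1$.

For the lower bound, let $\mathcal N$ count the indices $i\geq1$ with $\ell_i\in[N,2N]$. Then $\mathbb E^\bullet_\ell[\mathcal N]\ge cN^{-2b}$. Given one such index, with $\ell_i=k$, the expected number of later ones is at most $CN^{-b}\gamma^k/F_k^\bullet\le C$, by (2.8) and (3.4). Thus $\mathbb E^\bullet_\ell[\mathcal N^2]\le C\,\mathbb E^\bullet_\ell[\mathcal N]$, and $\mathbb P^\bullet_\ell(\Lambda\ge N)\ge cN^{-2b}$. This proves (3.6).

**Step 3: the tail.** Give weight $u\in[\frac12,1]$ to every vertex of the loop configuration. Denote the partition function by $F_\ell(u)$ and the parameters of its gasket by $R^u,S^u,\gamma^u$. The function $\varepsilon(u)=\gamma-\gamma^u$ decreases strictly and continuously to $0$.

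Subtracting the two versions of (2.1) gives $R-R^u\ge c(S-S^u)$ and, in the non-bipartite case, $S-S^u\ge c(R-R^u)$. So the non-zero differences are all of order $\varepsilon(u)$. The vertex weight therefore multiplies $m_{k,L}$ by a factor between $e^{-C\varepsilon(u)k}$ and $e^{-c\varepsilon(u)k}$. Formula (2.7) also computes $\partial_uF_\ell(u)$, with the same matrix $B$. Comparing with (3.5),
$$\mathbb E^\bullet_\ell\big[e^{-C\varepsilon(u)\Lambda}\big]\le\frac{\partial_uF_\ell(u)}{F_\ell^\bullet}\le\mathbb E^\bullet_\ell\big[e^{-c\varepsilon(u)\Lambda}\big].\tag{3.8}$$

The integral of the middle term over $[\frac12,1]$ is of order $\ell^{b-a}$ as $\ell\to\infty$. Let $\chi(x)$ be the Lebesgue measure of $\{u:\varepsilon(u)\le x\}$. By (3.6), $\Lambda\le C\ell$ with probability at least $\frac12$. The left inequality in (3.8) then gives $\chi(x)\le Cx^{a-b}$.

Since $\Lambda\ge\ell$, the right inequality gives $\int e^{-c\ell x}\chi(dx)\ge c\ell^{b-a}$. By the upper bound on $\chi$, the range $x>A/\ell$ contributes less than half of this when $A$ is large. Hence $\chi(x)\asymp x^{a-b}$, which means that
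$$1-u\asymp\varepsilon(u)^{a-b}.$$

Now fix $\ell$. By (3.6) and (3.8),
$$\mathbb E\big[V_\ell(1-u^{V_\ell-1})\big]\asymp\varepsilon(u)^{2b}\asymp(1-u)^\tau .$$
Equivalently, $\mathbb E[V_\ell\min(1,V_\ell/N)]\asymp N^{-\tau}$. This gives $\mathbb P(V_\ell>N)\le CN^{-1-\tau}$.

Since $0<\tau<1$, the last bound shows that the ranges $V_\ell\le N/A$ and $V_\ell>AN$ together contribute at most half of this expectation for large $A$. Hence $\mathbb P(V_\ell>N/A)\ge cN^{-1-\tau}$. The proof of Theorem 1.5 is complete. ∎

## 4 Invariance principles for clusters

### 4.1 The boundary of a dense cluster

For a plane tree $\mathfrak t$, let $\mathsf{Loop}'(\mathfrak t)$ be the graph in which each vertex and its children, in order, form a cycle. Let $\mu$ be a critical offspring distribution with $\mu([p,\infty))\sim cp^{-\alpha}$, where $1<\alpha<2$. Let $\mathfrak t_k$ be a $\mu$-Galton–Watson tree conditioned to have $k$ vertices.

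By [13, Theorem 4.1] and Duquesne's theorem [12], $k^{-1/\alpha}\cdot\mathsf{Loop}'(\mathfrak t_k)$ converges in distribution to a multiple of $\mathscr L_\alpha$. Moreover, the height of $\mathfrak t_k$ is $o(k^{1/\alpha})$ in probability. When $\mu$ is periodic, these statements hold along the possible values of $k$, as used in [20].

*Proof of Theorem 1.2.* Let $\hat F_p$ be the weight of configurations with a simple boundary of length $p$. The single edge is included when $p=2$, and $\hat F_0=1$.

Cut a configuration at the pinch points of its boundary. Loops avoid the root face, so each loop stays in one piece. If the piece containing the root edge has perimeter $p$, then an arbitrary configuration is attached at each of its $p$ boundary corners. In terms of generating functions,
$$F(x)=\hat F(xF(x)).\tag{4.1}$$
Iterating, we encode the boundary of $\mathfrak m_\ell$ by a tree $\mathfrak t$ with $\ell+1$ vertices, in which a vertex with $p$ children has weight $\hat F_p$.

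Put $x_c=1/\gamma$ and $y_c=x_cF(x_c)<\infty$. Then $\mathfrak t$ is a conditioned Galton–Watson tree with offspring distribution $\mu(p)=\hat F_p\,y_c^p/\hat F(y_c)$.

Since $a=2-b$, Theorem 1.1 gives $y_c-xF(x)\sim c(x_c-x)^{1-b}$ as $x\uparrow x_c$. By (4.1), the inverse of $x\mapsto xF(x)$ is $y\mapsto y/\hat F(y)$. Therefore
$$x_c-\frac{y}{\hat F(y)}\sim c\,(y_c-y)^{\alpha},\qquad\alpha=\frac1{1-b}\in(1,2).$$
Equivalently, as $r\uparrow1$,
$$\sum_p\mu(p)r^p=r+c(1-r)^\alpha(1+o(1)).$$
Thus $\mu$ is critical, and $\mu([p,\infty))\sim cp^{-\alpha}$ by [4, Theorem 8.1.6].

Up to multiple edges, $\partial\mathfrak m_\ell$ is obtained from $\mathsf{Loop}'(\mathfrak t)$ by contracting one edge in each cycle. This edge joins the parent to the child attached at the root vertex of the corresponding piece. A geodesic uses at most $2\operatorname{Height}(\mathfrak t)+1$ cycles, so the contraction changes distances by $o(\ell^{1/\alpha})$ in probability. The theorem follows. ∎

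### 4.2 The whole cluster

*Proof of Corollary 1.3.* After closing the root face, the gasket of $\mathfrak m_2$ is a bipartite $q$-Boltzmann map. By [15, Theorem 1.1], the stated convergence holds provided that
$$1+\Phi(r)-r\sim c\,(R-r)^{a-1/2}\qquad\text{as }r\uparrow R,$$
where $\Phi$ is the first coordinate in (2.1), taken at $S=0$.

With $q$ fixed, (2.2) gives $F_{2k}=\binom{2k}k\int_0^1R_u^k\,du$. By Theorem 1.1,
$$\int_0^1(R_u/R)^k\,du\sim c\,k^{1/2-a}.$$
Karamata's Tauberian theorem [4] and the monotonicity of $R_u$ imply $1-u\sim c(R-R_u)^{a-1/2}$. Finally, $1+\Phi(R_u)-R_u=1-u$ by (2.1), which gives the required expansion. ∎
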